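\documentclass[11pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{claim}{Claim}[section]
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\newtheorem*{theoremC}{Theorem C}
\newtheorem*{theoremM}{Ma\~n\'e's Theorem}
\newtheorem*{conj}{Goldberg--Milnor Conjecture}
\newcommand{\C}{\mathbb{C}}
\newcommand{\omC}{\widehat{\mathbb{C}}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\sm}{\setminus}
\newcommand{\wh}{\widehat}
\newcommand{\ov}{\overline}
\newcommand{\eps}{\varepsilon}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\md}{mod}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}
\title{On stable perturbations of parabolic Fatou domains}
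\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Goldberg and Milnor conjectured that a parabolic basin of a polynomial can be perturbed into an attracting one without changing the topological dynamics on the Julia set. We prove this for every polynomial without irrationally indifferent cycles, with no assumption on the critical orbits or on the Julia set. Irrationally indifferent cycles are also allowed if they are joined to a critical point by an internal ray, as happens for rotation numbers of bounded type. This reduces the full conjecture to the conjectured existence of star-like Mother Hedgehogs. We obtain the same conclusion for every rational map whose recurrent critical orbits do not accumulate on the parabolic cycle.
\end{abstract}

\section{Introduction}

Consider a rational map $f$ of degree $d\geq2$, with {\bf Fatou set} $F(f)$ and {\bf Julia set} $J(f)$; see \cite{M} for the basic theory. The components of $F(f)$ are the {\bf Fatou domains}. A parabolic cycle $\OO$ of $f$ lies on the boundary of finitely many periodic Fatou domains whose orbits converge to it, and these form its {\bf immediate basin}. A small perturbation of $f$ may change the Julia set drastically. Goldberg and Milnor \cite{GM} proposed that a well-chosen one does not.

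\begin{conj}
Every polynomial with a parabolic cycle has arbitrarily small perturbations which turn the immediate basin of that cycle into attracting basins, and which are topologically conjugate to it on the Julia sets.
\end{conj}

We use the following precise form. The cycle $\OO$ {\bf has stable perturbations} if, for every $\eps>0$, there are a rational map $g$ of degree $d$ and a homeomorphism $h$ of $\omC$, within uniform spherical distance $\eps$ of $f$ and of the identity respectively, such that
\begin{itemize}
\item $h(J(f))=J(g)$, and $h\circ f=g\circ h$ on $J(f)$;
\item $h(\OO)$ is a repelling cycle, and $h$ maps each component of the immediate basin of $\OO$ onto a periodic attracting Fatou domain of $g$;
\item $h$ is a conformal conjugation on the Fatou domains outside the basin of $\OO$;
\item $g$ is a polynomial if $f$ is.
\end{itemize}

The geometrically finite case of the conjecture is due to Ha\"issinsky \cite{Ha2} for polynomials with connected Julia sets, and to Cui--Tan \cite{CT} and Kawahira \cite{Ka} for rational maps. Ha\"issinsky's surgery \cite{Ha1} goes the opposite way, from attracting to parabolic, under a non-recurrence condition. Petersen and Roesch \cite{PR} conjugated the maps $z+1/z+A$ with connected Julia sets to quadratic polynomials on their filled Julia sets.

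Recently N.~Gao, Y.~Gao and Peng \cite{GGP1} introduced {\bf simple parabolic maps} as models for infinitely-connected parabolic domains. Such a map has a completely invariant parabolic domain, and each of its Julia components is a point or a Jordan curve bounding an eventually superattracting domain; we will not need the remaining conditions in the definition. They proved the following for Cantor Julia sets in \cite[Theorem 1.3]{GGP1}, and in general in \cite{GGP2}.

\begin{theoremA}[Gao--Gao--Peng]
A simple parabolic map is a limit of rational maps which have a completely invariant attracting domain and are topologically conjugate to it on the Julia sets.
\end{theoremA}

Their proof depends on quasiconformal rigidity and on the absence of invariant line fields, both of which are open for general polynomials. Our results need neither.

Let $\alpha$ be an irrationally indifferent fixed point of a polynomial $P$. A {\bf critical internal ray} at $\alpha$ is an arc $\gamma$ in the filled Julia set, from $\alpha$ to a critical point, with the following properties. Every iterate of $P$ is injective on $\gamma$. The arcs $\gamma_n=P^n(\gamma)$ meet pairwise only at $\alpha$, where they have the cyclic order of an orbit of an irrational rotation. Finally, $\ov{\bigcup_n\gamma_n}$ contains no parabolic point.

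\begin{theorem}\label{thm:poly}
Let $\OO$ be a parabolic cycle of a polynomial $f$, and let $q$ be the period of the components of its immediate basin. Then $\OO$ has stable perturbations in each of the following cases.
\begin{itemize}
\item[(1)] Every irrationally indifferent fixed point of $f^q$ has a critical internal ray.
\item[(2)] $J(f)$ is connected, and at the points of $\OO$ every sector between consecutive landing rays contains an attracting petal.
\end{itemize}
In particular, the Goldberg--Milnor conjecture holds for every polynomial without irrationally indifferent cycles.
\end{theorem}

In case (1), $f$ may be infinitely renormalizable, $J(f)$ need not be connected or locally connected, and critical orbits may be dense in $J(f)$. A fixed Siegel disk of bounded type is a quasi-disk with a critical point on its boundary \cite{Z}, so its center has a critical internal ray. Such cycles are therefore allowed as well.

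We do not settle the conjecture in full. It remains open when $f^q$ has an irrationally indifferent fixed point without a critical internal ray. No such point is expected to exist: conjecturally each one is the center of a Mother Hedgehog, an invariant compact star of rotating arcs which contains a critical point. For quadratic polynomials see \cite{DL,DLi}, and for recent progress in higher degree see \cite{DLZ}. We do not use these works.

Theorem \ref{thm:poly} is deduced from a criterion for rational maps. Put $\OO'=f^{-1}(\OO)\sm\OO$. A {\bf pullback} of level $n\geq0$ of a set $S$ is a component of $f^{-n}(S)$. A compact set $\Gamma\subset\omC\sm\OO$ is {\bf admissible} if the closure of $\bigcup_{n\geq0}f^n(\Gamma)$ is disjoint from $\OO'$. We call $\OO$ {\bf tame} if
\begin{itemize}
\item[(T1)] each point of $\OO$ has arbitrarily small neighborhoods with admissible boundary;
\item[(T2)] all pullbacks of all disks in some neighborhood of $\OO'$ are simply-connected.
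\end{itemize}

\begin{theorem}\label{thm:tame}
Every tame parabolic cycle of a rational map has stable perturbations.
\end{theorem}

The next result contains the geometrically finite case and Theorem A.

\begin{theorem}\label{thm:rat}
A parabolic cycle $\OO$ of a rational map $f$ has stable perturbations if it is disjoint from the $\omega$-limit set of every recurrent critical point, or if $f$ is a simple parabolic map.
\end{theorem}

To prove Theorem \ref{thm:tame}, we modify $f$ in small petals, using a variant of the plumbing surgery of \cite{CT}. The new map preserves a Beltrami coefficient whose dilatation is unbounded near every iterated preimage of $\OO$, and the problem is to integrate it. Pullbacks of the petals may have unbounded degree and bad shape. We cover them by pullbacks of bounded degree, selected by first entry times. The covering sets keep their good shape under any solution of the Beltrami equation which is close to the identity. Conversely, good shape forces the solution to be still closer to the identity, so a continuity argument applies. The estimates adapt ideas of Schramm \cite{S} and Heinonen--Koskela \cite{HK}.

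Section 2 contains the distortion estimates, and Section 3 the local surgery. Theorem \ref{thm:tame} is proved in Section 4, Theorem \ref{thm:rat} in Section 5, and Theorem \ref{thm:poly} in Section 6.

By a {\bf disk} we mean a bounded Jordan domain. We write $|E|$ for the Euclidean diameter of $E$, $B(z,r)$ for a round disk, and $A(z;t,r)=B(z,r)\sm\ov{B(z,t)}$. The {\bf filling} $\wh E$ of a continuum $E\subset\C$ is obtained by adding its bounded complementary components, and $E$ is {\bf full} if $\wh E=E$.

\section{Quasiconformal maps with exceptional continua}

Fix $R>0$. A quasiconformal map $\phi$ of $\C$ is {\bf normalized} if it is conformal for $|z|>R$ and $\phi(z)=z+O(1/z)$ at infinity. Then $\phi(B(0,R))\subset B(0,2R)$. For $|z|\geq2R$ we have $\phi(z)-z=O(1/z)$ and $\phi'(z)-1=O(1/z^2)$, with constants depending only on $R$.

We use the following observation twice. Let $u$ be a real function which is absolutely continuous on a rectifiable curve $\gamma$, and let $\EE$ be a countable family of compact sets. Since $u(\gamma)$ is an interval,
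\begin{equation}\label{eq:osc}
|u(\gamma)|\leq\int_{\gamma\sm\bigcup\EE}|du|+\sum_{E\in\EE,\ E\cap\gamma\neq\emptyset}|u(E)|.
\end{equation}

\begin{lemma}\label{lem:close}
For every $\eps>0$ there is $\sigma>0$ with the following property. Let $\phi$ be normalized, with $\bar\partial\phi=0$ almost everywhere outside the union of a countable family $\EE$ of compact sets. If $\sum_{E\in\EE}|E|\,|\phi(E)|\leq\sigma$, then $\sup|\phi-\id|\leq\eps$.
\end{lemma}

\begin{proof}
Write $\phi=u+iv$ and $\phi'=\partial\phi$. Put $G=\C\sm\bigcup\EE$ and $S=[-L,L]^2$, with $L$ large. Let $I$ be the outward flux of the vector field $\phi-\id$ through $\partial S$. By Green's formula,
\[\int_{S\cap G}|\phi'|^2\leq\area\phi(S)=4L^2+I+O(L^{-2}).\]
Apply \eqref{eq:osc} to $u$ on horizontal segments of $S$ and to $v$ on vertical ones, and integrate. As $u_x=v_y=\re\phi'$ on $G$, this gives
\[8L^2+I\leq2\int_{S\cap G}|\re\phi'|+2\sigma.\]
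Now $(\im\phi')^2\leq|\phi'|^2-2|\re\phi'|+1$. Letting $L\to\infty$, we get $\int_G(\im\phi')^2\leq2\sigma$.

Fix $L$, independent of $\phi$, so that $|\phi-\id|\leq\eps/8$ outside $S$. Apply \eqref{eq:osc} to $v$ on $\gamma_y=[-L,L]+iy$. Then
\[\int_{-L}^L|v(\gamma_y)|\,dy\leq2L\sqrt{2\sigma}+\sigma.\]
So for small $\sigma$, every interval of length $\eps/8$ contains a number $y$ such that $|v-y|\leq\eps/4$ on the whole line $\im z=y$. The function $v$ has no local extrema, and $v-\im z\to0$ at infinity. Considering the strips between these lines, we obtain $|v-\im z|\leq\eps/2$ everywhere. The same argument applies to $u$.
\end{proof}

Let $\EE$ be a countable family of non-degenerate continua, where each $E\in\EE$ comes with an open set $E^+\supset E$, its {\bf collar}. The family is {\bf $C$-regular}, with $C\geq1$, if
\begin{itemize}
\item $E^+$ contains the $(|E|/C)$-neighborhood $N_E$ of $E$;
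\item the $|E|$-neighborhood of $E$ contains a Borel set $A_E$ of area at least $|E|^2/C$, and no point lies in more than $C$ of the sets $A_E$.
\end{itemize}
If all members lie in $B(0,2R)$, it follows that
\begin{equation}\label{eq:sum}
\sum_{E\in\EE}|E|^2\leq C^2\area B(0,6R).
\end{equation}

\begin{lemma}\label{lem:grad}
Let $\EE$ be $C$-regular, let $W$ be a Borel set, and let $\phi$ be a quasiconformal map of $\C$ with dilatation at most $K$ on $W\sm\bigcup\EE$. There is a Borel function $\rho\geq0$ with
\[\int_\C\rho^2\leq C'\Big(K\area\phi(W)+\sum_{E\in\EE}|\phi(E)|^2\Big),\qquad C'=C'(C),\]
such that $|\phi(\gamma)|\leq\int_\gamma\rho$ for all rectifiable curves $\gamma\subset W$ contained in no collar, apart from a family of modulus zero.
\end{lemma}

\begin{proof}
Put $a_E=C|\phi(E)|/|E|$ and
$\rho=\|D\phi\|\,1_{W\sm\bigcup\EE}+\sum_Ea_E1_{N_E}$.
A curve which meets $E$ and leaves $E^+$ has length at least $|E|/C$ in $N_E$. By Fuglede's theorem, $\phi$ is absolutely continuous and obeys the chain rule on all curves outside a family of modulus zero. So the bound on $|\phi(\gamma)|$ follows from \eqref{eq:osc}, applied to the functions $\re(e^{i\theta}\phi)$.

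The square of the first term of $\rho$ has integral at most $K\area\phi(W)$. For the second term we use Bojarski's argument \cite{B}. Let $\psi\geq0$ be in $L^2$, with maximal function $M\psi$. Then $\int_{N_E}\psi\leq C_1\int_{A_E}M\psi$, with $C_1=C_1(C)$. By duality, the maximal inequality and the bounded overlap,
\[\Big\|\sum a_E1_{N_E}\Big\|_2^2\leq C_2\Big\|\sum a_E1_{A_E}\Big\|_2^2\leq C_3\sum a_E^2|E|^2.\qedhere\]
\end{proof}

Recall Teichm\"uller's estimate. If $E$ is a full continuum in a bounded simply-connected domain $W$, and $\md(W\sm E)\geq m>0$, then
\begin{equation}\label{eq:teich}
\dist(E,\partial W)\geq\kappa(m)|E|,\qquad\kappa(m)>0,\quad\lim_{m\to\infty}\kappa(m)=\infty.
\end{equation}

\begin{lemma}\label{lem:koebe}
Let $\varphi:W\to V$ be a proper holomorphic map of degree at most $k$ between bounded simply-connected domains. Let $Q\subset V$ be a full continuum and $E$ a component of $\varphi^{-1}(Q)$.
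\begin{itemize}
\item[(1)] $\md(W\sm E)\geq\md(V\sm Q)/k$.
\item[(2)] If $Q$ has hyperbolic diameter at most $L$ in $V$, then $|E|\leq C\dist(E,\partial W)$, with $C=C(k,L)$. If $Q$ also contains a hyperbolic disk $\Delta$ of radius $1/L$, then $|E|^2\leq C\area(E\cap\varphi^{-1}(\Delta))$.
\end{itemize}
\end{lemma}

\begin{proof}
For (1), pull back the extremal metric of $V\sm Q$. The first part of (2) follows from (1) and \eqref{eq:teich}. Let $z\in E$ be a preimage of the center of $\Delta$. By the Schwarz lemma, the hyperbolic disk of radius $1/L$ about $z$ lies in $E\cap\varphi^{-1}(\Delta)$. It contains a round disk of radius comparable to $\dist(z,\partial W)$.
\end{proof}

\section{The local surgery}

Let $\OO$ be a parabolic cycle of $f$. We choose the coordinate so that $\infty\in F(f)$, keeping the given one if $f$ is a polynomial. Put $B(r)=\bigcup_{p\in\OO}B(p,r)$. Fix $r_0$ so small that the closed disks forming $\ov{B(r_0)}$ are disjoint, avoid $\OO'$, and contain no critical values except possibly their centers. For $r\leq r_0$, let $B'(r)$ be the union of the components of $f^{-1}(B(r))$ which meet $\OO'$. The other components meet $\OO$ and are mapped univalently.

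Let $\Phi$ be a Fatou coordinate on the basin of $\OO$, scaled so that $\Phi\circ f=\Phi+1$. Set
\[S_T=\{\re\zeta\leq T,\ |\im\zeta|\leq T\},\qquad H_T=\C\sm S_T.\]
Let $T$ be large. For each attracting direction $v$ at a point $p\in\OO$, there is a univalent inverse branch $\Psi_v$ of $\Phi$ near $\ov{H_T}$ with
\[f\circ\Psi_v(\zeta)=\Psi_{f(v)}(\zeta+1),\qquad\Psi_v(\zeta)\to p\ \text{ as }\zeta\to\infty.\]
Indeed, the flower theorem \cite[\S10]{M} provides $\Psi_v$ on a sector of opening $3\pi/2$, and the functional equation extends it to the left inside the adjacent repelling petals. The image $\Psi_v(H_T)$ is an attracting petal together with its two sepals, as in \cite[Section 2]{CT}. These images are disjoint, and we denote their union by $\Pi=\Pi_T$. It is forward invariant and shrinks to $\OO$ as $T\to\infty$. We always assume $\ov\Pi\subset B(r_0)$.

We also fix a system of repelling petals in $B(r_0)$ which is invariant under the local inverse of $f$, and on which the iterates of this inverse tend to $\OO$ uniformly. Together with $\Pi$, they cover a punctured neighborhood of $\OO$.

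Let $\mathcal C$ be the cylinder $\C/4Ti\mathbb Z$ with the end $\re\zeta=+\infty$ filled in. It is isomorphic to $\C$, and the translation by $1$ acts on it as a linear contraction. The projection embeds $S_{T+1}$ in $\mathcal C$. In both $\C$ and $\mathcal C$, the complement of this half-strip is a topological half-plane with polygonal boundary. So the embedding extends to a piecewise smooth homeomorphism $\chi:\C\to\mathcal C$ which is quasiconformal on bounded sets. The map $\tau(\zeta)=\chi^{-1}(\chi(\zeta)+1)$ equals $\zeta+1$ on $S_T$, and hence sends $H_T$ onto $H_T+1$. Define
\[f_T=\begin{cases}\Psi_{f(v)}\circ\tau\circ\Psi_v^{-1}&\text{on }\Psi_v(H_T),\\ f&\text{on }\omC\sm\Pi.\end{cases}\]
Let $\mu$ be the Beltrami coefficient on $\Pi$ of the maps $\chi\circ\Psi_v^{-1}$.

\begin{lemma}\label{lem:model}
The map $f_T$ has the following properties.
\begin{itemize}
\item[(1)] It is a branched covering of degree $d$, locally quasi-regular off $\OO$, and $f_T\to f$ uniformly as $T\to\infty$. Each component of $\Pi$ contains a periodic point of $f_T$ whose cycle attracts that component locally uniformly.
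\item[(2)] $f_T^*\mu=\mu$ on $\Pi$, and $\mu=0$ on $\Pi\sm f(\Pi)$.
\item[(3)] Let $G$ be the local inverse of $f_T$ preserving $\OO$. On some neighborhood $N$ of $\OO$, all $G^n$ are defined, take values in $B(r_0)$, and tend to $\OO$ uniformly.
\end{itemize}
\end{lemma}

\begin{proof}
The map $f_T$ is $f$ precomposed with a homeomorphism which preserves each component of $\Pi$ and is the identity elsewhere. Also $\tau$ is conjugate to a linear contraction, with fixed point in $H_T$. This gives (1). Statement (2) holds because $\chi$ conjugates $\tau$ to a conformal map and is conformal on $H_T\sm(H_T+1)\subset S_{T+1}$.

For (3), consider first $z=\Psi_v(\zeta)\in\Pi$ close to $\OO$. Then $\re\chi(\zeta)$ is very negative. So the points $\chi(\zeta)-n$ stay outside $\chi(S_T)$, and $\tau^{-n}(\zeta)\to\infty$ uniformly within $H_T$. Any other point close to $\OO$ lies in $\OO$ or in a repelling petal. Its local backward $f$-orbit avoids $\Pi$, so it is also its $G$-orbit.
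\end{proof}

For $\delta>0$, define a Beltrami coefficient $\mu_\delta$ with $\|\mu_\delta\|_\infty<1$ as follows. On $\Pi$, it equals $\mu$ outside $B(\delta)$ and $0$ in $B(\delta)$. Extend it to the basin of $\OO$ by pulling back under the first entry map of $f$ to $\Pi$, and by $0$ elsewhere. Then $f^*\mu_\delta=\mu_\delta$ off $\Pi$, and
\begin{equation}\label{eq:inv}
f_T^*\mu_\delta=\mu_\delta\quad\text{outside }\ \Pi\cap\big(B(\delta)\cup f_T^{-1}(B(\delta))\big).
\end{equation}
The excluded set shrinks to $\OO$ as $\delta\to0$. For $r\leq r_0$, put
\[\Omega(r)=B(r)\cup\bigcup_{n\geq0}f^{-n}(B'(r)).\]
If $z\notin\Pi$ and $f(z)\in f(\Pi)\cap B(r)$, then $z\in B'(r)$, because the preimage of $f(z)$ near $\OO$ belongs to $\Pi$. With Lemma \ref{lem:model} (2), this shows:
\begin{itemize}
\item[$(\ast)$] Off $\Omega(r)$, the dilatation of $\mu_\delta$ is at most a constant $K(T,r)$ independent of $\delta$. If $\Pi\subset B(r)$, then $\mu_\delta=0$ off $\Omega(r)$.
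\end{itemize}

\section{Construction of stable perturbations}

In this section $\OO$ is tame, and we prove Theorem \ref{thm:tame}. We first cover $\Omega(r)$ by regular families. We then show that the maps integrating $\mu_\delta$ are close to the identity (Proposition \ref{pro:close}) and accumulate on a homeomorphism (Proposition \ref{pro:equi}).

\subsection{Boxes}

Fix a large $T_0$, and let $G$ and $N$ be given by Lemma \ref{lem:model} for $T=T_0$. By (T1), there is a neighborhood $N_0\Subset N$ of $\OO$ with admissible boundary. The neighborhoods $N_k=G^k(N_0)$ shrink to $\OO$. The $f$-orbit of a point of $\partial N_k$ stays in $B(r_0)$ until it meets $\Pi_{T_0}\cup\partial N_0$. Fix $R$ such that $B(0,R)$ contains $J(f)\cup\ov{B(r_0)}$. Every compact subset of $F(f)$ is admissible, since its orbit can accumulate on $J(f)$ only at parabolic points. Let $X$ be the closure of the forward orbit of
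\[\Pi_{T_0}\cup\{|z|\geq R\}\cup\bigcup_k\partial N_k.\]
Then $f(X)\subset X$, $\OO\subset X$ and $X\cap\OO'=\emptyset$. From now on $T\geq T_0$, so $\Pi\subset X$.

Let $B_0$ be a union of disjoint small round disks centered at the points of $\OO'$, for which (T2) holds. We take it disjoint from $X$, and from the orbit of each critical value whose orbit closure avoids $\OO'$. All pullbacks of $B_0$ avoid $X$, so they lie in $B(0,R)$.

A {\bf box} is a union $Q\subset B_0$ of full continua $Q(x)$, $x\in\OO'$, with $x\in\operatorname{int}Q(x)$ and $f(\partial Q)\subset X$. Filling the closures of the components of $f^{-1}(N_k)$ which meet $\OO'$, we get arbitrarily small boxes. No point of $\partial Q$ returns to $B_0$. Therefore:
\begin{itemize}
\item[$(\ast\ast)$] A pullback of positive level of a subset of $B_0$ is contained in every box that it meets.
\end{itemize}
If an orbit starting at $z$ first meets $Q$ at time $n\geq0$, the pullback of $Q$ of level $n$ containing $z$ is called a {\bf landing piece} of $Q$. By $(\ast\ast)$, all of its points have the same first entry time. So distinct landing pieces are disjoint. Put $D=2^{2d-2}$.

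\begin{lemma}\label{lem:degree}
For each box $Q$ there is a union $V\subset B_0$ of disks $V(x)\supset Q(x)$ with the following property. If $L$ is a landing piece of $Q$ of level $n$, then $f^n$ has degree at most $D$ on the pullback of $V$ of level $n$ containing $L$.
\end{lemma}

\begin{proof}
If the orbit of a critical value $v$ meets $B_0$, then it meets $Q$, say first at time $n(v)$. Choose $V$ to avoid the finitely many points $f^j(v)$ with $j<n(v)$.

Let $W_j$ be the pullback of $V$ of level $j$ containing $f^{n-j}(L)$. Suppose that $W_j$, with $j\geq1$, contains a critical point $c$, and put $v=f(c)$. Then $f^{j-1}(v)\in V$, so $i=j-1-n(v)\geq0$ and $W_i$ meets $Q$. If $i\geq1$, then $(\ast\ast)$ gives $f^{n-i}(L)\subset Q$, which is false. Thus $j=n(v)+1$, and each critical point lies in at most one of $W_1,\dots,W_n$. These domains are simply-connected by (T2), so the Riemann--Hurwitz formula gives the bound.
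\end{proof}

Fix a box $Q_0$, and let $V_0^*$ be given by Lemma \ref{lem:degree}. Choose disks $V_0(x)$ with $Q_0(x)\subset V_0(x)\Subset V_0^*(x)$, and round disks $\Delta(x)\subset Q_0(x)\cap F(f)$. Denote their unions by $V_0$ and $\Delta$. There are $\eps_0,L_0>0$ such that, for any homeomorphism $h$ of $\C$ with $|h-\id|\leq\eps_0$, the set $h(Q_0(x))$ has diameter at most $L_0$ and $h(\Delta(x))$ contains a disk of radius $1/L_0$, both in the hyperbolic metric of $h(V_0(x))$.

Call a normalized quasiconformal map $h$ {\bf controlled} if $|h-\id|\leq\eps_0$ and its Beltrami coefficient $\nu$ satisfies $f^*\nu=\nu$ off $X$. The identity is controlled. For a controlled $h$ and a pullback $W$ of $B_0$ of level $n$, the maps $h\circ f^j\circ h^{-1}$, $j\leq n+1$, are holomorphic on $h(W)$.

In particular, let $E\subset E^+$ be pullbacks of $Q_0\subset V_0$ of level $n$, such that $f^n$ has degree at most $dD^2$ on $E^+$. Lemma \ref{lem:koebe} gives, for all controlled $h$,
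\begin{equation}\label{eq:shape}
|h(E)|\leq C\dist\big(h(E),\partial h(E^+)\big),\qquad|h(E)|^2\leq C\area h\big(E\cap f^{-n}(\Delta)\big),
\end{equation}
with $C$ independent of $E$ and $h$.

\begin{lemma}\label{lem:mod}
There are $\Lambda>1$ and $c>0$ with the following property. Let $\Lambda s\leq r_0$ and $B'(s)\subset Q_0$. If $h$ is controlled and has dilatation at most $K$ off $\Omega(s)$, then $\md h(A(p;s,\Lambda s))\geq c/K$ for $p\in\OO$.
\end{lemma}

\begin{proof}
Give each landing piece $L$ of $Q_0$ the collar $L^+$ obtained by pulling back $V_0$. The corresponding pullback of $V_0^*$ avoids $p$. Hence $|L^+|\leq C_1\dist(L^+,p)$, by Lemma \ref{lem:koebe} applied to $\ov{V_0}\subset V_0^*$. Put $\Lambda=C_1+2$ and $A=A(p;s,\Lambda s)$. Then no collar meets both boundary circles of $A$.

The pieces $L$ which meet $\ov A$ are disjoint and lie in $B(p,\Lambda^2s)$. So $\sum|L|^2\leq C_2s^2$, by \eqref{eq:shape} for the identity. By \eqref{eq:shape} for $h$, their images form a $C$-regular family. They also cover $\ov A\cap\Omega(s)$. Apply Lemma \ref{lem:grad} to $h^{-1}$ on $h(\ov A)$. We get a metric of area at most $C_3Ks^2$ in which almost every curve crossing $h(A)$ has length at least $s$.
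\end{proof}

\subsection{Regular covers}

Let $Q\subset Q_0$ be a box, and let $t<r\leq r_0$ satisfy $B'(r)\subset Q$. The family $\EE=\EE(Q,r,t)$ consists of three types of continua.
\begin{itemize}
\item[I.] The disks $\ov{B(p,t)}$, $p\in\OO$, with collars $B(p,r)$.
\item[II.] The pullbacks of $\ov{B'(t)}$ which lie in a landing piece of $Q$ of the same level. The collar is the corresponding pullback of $B'(r)$.
\item[III.] Suppose that the orbit of $z$ first meets $Q$ at time $j$, and that $m$ is the first time after $j$ at which it meets $Q_0$. Take the pullback of $Q_0$ of level $m$ containing $z$. The collar is the corresponding pullback of $V_0$.
\end{itemize}
The annuli supplied by Lemma \ref{lem:degree} for a small box $Q$ may be very thin. The purpose of type III is to use the fixed annuli $V_0\sm Q_0$ instead.

\begin{lemma}\label{lem:cover}
The family $\EE$ has the following properties.
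\begin{itemize}
\item[(1)] Every pullback of $B'(t)$ lies in a member of $\EE$, so $\EE$ covers $\Omega(t)$. Every collar lies in $B(r)$ or in a landing piece of $Q$.
\item[(2)] There is $C_0$, independent of $Q,r,t$, such that $h(\EE)$ is $C_0$-regular for every controlled $h$ satisfying
\begin{equation}\label{eq:sep}
\md h(A(p;t,r))\geq1\quad\text{for all }p\in\OO.
\end{equation}
\item[(3)] $\sum_{E\in\EE}|E|^2\to0$ as $Q$ shrinks to $\OO'$ and $t/r\to0$.
\end{itemize}
\end{lemma}

\begin{proof}
(1) Let $S$ be a pullback of $B'(t)$ of level $n$. Take $z\in S$, with first entry time $j\leq n$ to $Q$. If $j=n$, then $S$ lies in a member of type II. Otherwise the time $m$ in III exists, and $m\leq n$. We have $f^m(S)\subset Q_0$, trivially if $m=n$ and by $(\ast\ast)$ if $m<n$. So $S$ lies in a member of type III. For a collar of type III, $(\ast\ast)$ gives $f^j(E^+)\subset Q$, so $E^+$ lies in a landing piece of $Q$. For the other types the assertion is clear.

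(2) Let $E$ be of type III. By (1) and Lemma \ref{lem:degree}, $f^j$ has degree at most $D$ on $E^+$. Moreover, $f^{j+1}(E)$ is a landing piece of $Q_0$. So $f^m$ has degree at most $dD^2$ on $E^+$, and \eqref{eq:shape} holds. It also follows that all points of $E$ have the same times $j$ and $m$. Hence the members of type III are disjoint, and we may take $A_{h(E)}=h(E)$.

For $E$ of type I or II, an iterate of $f$ maps $E^+$ onto some $B(p,r)$ with degree at most $dD$. So $\md h(E^+\sm E)\geq1/(dD)$ by \eqref{eq:sep} and Lemma \ref{lem:koebe}. By \eqref{eq:teich}, the set $h(E^+)$ contains a neighborhood of $h(E)$ of radius comparable to $|h(E)|$, which we take as $A_{h(E)}$. A landing piece contains at most $D$ members of type II, so these collars overlap at most $D+1$ times.

(3) For types I and II, the moduli of $E^+\sm E$ tend to infinity uniformly as $t/r\to0$. So $|E|^2=o(1)\area E^+$ by \eqref{eq:teich}, and we sum using the bounded overlap. For type III, \eqref{eq:shape} bounds the sum by $C\area\big(F(f)\cap\bigcup_nf^{-n}(Q)\big)$. This tends to $0$ by bounded convergence, since no orbit in $F(f)$ accumulates on $\OO'$.
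\end{proof}

\subsection{Convergence}

Let $T$ be so large that $\Pi\subset B(r)$ for some $r$ with $B'(r)\subset Q_0$. By $(\ast)$, $\mu_\delta$ vanishes outside $B(0,R)$. Let $h_\delta$ be the normalized map with Beltrami coefficient $\mu_\delta$.

\begin{proposition}\label{pro:close}
Let $0<\eps<\eps_0$. If $T$ is large enough, then $|h_\delta-\id|\leq\eps$ for all $\delta>0$. In particular, $h_\delta$ is controlled.
\end{proposition}

\begin{proof}
Let $\sigma$ be given by Lemma \ref{lem:close}. By Lemma \ref{lem:cover} (3), we can choose $Q,r,t$ so that
\[C_0^2\area B(0,6R)\sum_{E\in\EE}|E|^2\leq\sigma^2\qquad\text{and}\qquad c\lfloor\log_\Lambda(r/t)\rfloor\geq1.\]
Take $T$ with $\Pi\subset B(t)$, and fix $\delta$. For $\lambda\in[0,1]$, let $h^\lambda$ be the normalized map with coefficient $\lambda\mu_\delta$. This coefficient vanishes off $\Omega(t)$ by $(\ast)$.

Suppose that $|h^\lambda-\id|\leq\eps_0$, so that $h^\lambda$ is controlled. Lemma \ref{lem:mod} with $K=1$ and the Gr\"otzsch inequality give \eqref{eq:sep}. So $h^\lambda(\EE)$ is $C_0$-regular. By \eqref{eq:sum} and the Cauchy--Schwarz inequality, $\sum|E|\,|h^\lambda(E)|\leq\sigma$. Lemma \ref{lem:close} now gives $|h^\lambda-\id|\leq\eps$.

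Thus the continuous function $\lambda\mapsto\sup|h^\lambda-\id|$ omits the interval $(\eps,\eps_0]$. It vanishes at $0$, so it is at most $\eps$ at $1$.
\end{proof}

\begin{proposition}\label{pro:equi}
Fix $T$ as in Proposition \ref{pro:close}. Along some sequence $\delta\to0$, the maps $h_\delta$ converge uniformly to a homeomorphism of $\omC$.
\end{proposition}

\begin{proof}
We first recover \eqref{eq:sep} at scales smaller than $\Pi$.

\begin{claim}\label{claim:sep}
For every small $r>0$ there is $t<r$ such that \eqref{eq:sep} holds for the identity, and for $h_\delta$ with all sufficiently small $\delta$.
\end{claim}

\begin{proof}
Let $G$ and $N$ be given by Lemma \ref{lem:model} for this $T$. Fix $s$ as in Lemma \ref{lem:mod} with $\ov{B(\Lambda s)}\subset N$, and put $A=A(p;s,\Lambda s)$. By $(\ast)$, $\md h_\delta(A)\geq c/K(T,s)$ for all $\delta$. When $n$ runs through the multiples of the period of $p$, the annuli $G^n(A)$ surround $p$ and shrink to it. Choose more than $K(T,s)/c$ disjoint ones in $B(p,r)$, and take $t$ so small that they lie in $A(p;t,r)$. For small $\delta$, \eqref{eq:inv} shows that their images under $h_\delta$ are all conformally isomorphic to $h_\delta(A)$. Apply the Gr\"otzsch inequality. Decreasing $t$ takes care of the identity.
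\end{proof}

Choose families $\EE_k=\EE(Q_k,r_k,t_k)$, $k\geq1$, inductively, with $t_k$ given by Claim \ref{claim:sep}, $Q_{k+1}\subset B'(t_k)$ and $r_{k+1}<t_k$. By Lemma \ref{lem:cover} (1), every collar of $\EE_{k+1}$ lies in a member of $\EE_k$.

Fix $k$. Let $h$ be the identity, or $h_\delta$ with $\delta$ small. Then $h(\EE_1),\dots,h(\EE_k)$ are $C_0$-regular, so $|h(E^+)|\geq(1+2/C_0)|h(E)|$ for all their members. Hence
\[|h(E^+)|\leq\eta_k:=4R(1+2/C_0)^{1-k}\qquad\text{for all }E\in\EE_k.\]
By $(\ast)$, the dilatation of $h_\delta$ is at most $K(T,t_k)$ off $\bigcup\EE_k$. Apply Lemma \ref{lem:grad} on $W=B(0,3R+1)$, either to $\phi=h_\delta$ and $\EE_k$, or to $\phi=h_\delta^{-1}$ and $h_\delta(\EE_k)$. By \eqref{eq:sum}, we have $\int\rho^2\leq M_k$ in both cases, with $M_k$ independent of $\delta$.

Let $|z|\leq3R$ and $0<s<1$. By the length-area inequality, there is a non-exceptional circle $\gamma$ about $z$, with radius in $(s,\sqrt s)$, such that $\int_\gamma\rho\leq(4\pi M_k/\log(1/s))^{1/2}$. If $\gamma$ lies in a collar, then $|\phi(\gamma)|\leq\eta_k$. Otherwise $|\phi(\gamma)|\leq\int_\gamma\rho$. As $\phi$ is a homeomorphism of $\C$,
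\[|\phi(B(z,s))|\leq\eta_k+\big(4\pi M_k/\log(1/s)\big)^{1/2}.\]
Choosing first $k$ and then $s$, we see that $h_\delta$ and $h_\delta^{-1}$ are equicontinuous on $\ov{B(0,3R)}$ along any sequence $\delta\to0$. For $|z|>2R$ they are normalized univalent functions. The proposition follows from the Arzel\`a--Ascoli theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:tame}]
Let $h$ be the limit in Proposition \ref{pro:equi}, and put $g=h\circ f_T\circ h^{-1}$. This is the uniform limit of the maps $h_\delta\circ f_T\circ h_\delta^{-1}$. By \eqref{eq:inv}, these are holomorphic outside sets shrinking to $h(\OO)$. So $g$ is continuous, and holomorphic off a finite set. It is therefore rational of degree $d$. If $f$ is a polynomial, then $g^{-1}(\infty)=\{\infty\}$. As $T\to\infty$, we have $h\to\id$ and $g\to f$, by Proposition \ref{pro:close} and Lemma \ref{lem:model}.

Outside the basin $\mathcal A$ of $\OO$, the map $h$ conjugates $f$ to $g$. It is conformal on $F(f)\sm\mathcal A$, where all $\mu_\delta$ vanish. By Lemma \ref{lem:model}, the cycle $h(\OO)$ is repelling, each component of $h(\Pi)$ contains an attracting periodic point, and $h(\mathcal A)$ is the union of the basins of these points. Hence $J(g)=\partial h(\mathcal A)=h(J(f))$, and all the required properties hold.
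\end{proof}

\section{Tame cycles of rational maps}

Compact subsets of $F(f)$ are admissible. Finite unions, closed subsets, images and preimages of admissible sets are admissible. The following criterion is also immediate from the definition.
\begin{itemize}
\item[(A)] Let $\Gamma$ be compact and disjoint from $\bigcup_nf^{-n}(\OO)$. If $f^k(\Gamma)\subset\Gamma\cup\Gamma'$ for some $k\geq1$ and some admissible $\Gamma'$, then $\Gamma$ is admissible.
\end{itemize}
For $p\in\OO$ and an admissible $\Gamma$, let $W_p(\Gamma)$ be the component of $\omC\sm\Gamma$ containing $p$. In analogy with the fibers of polynomials (see \cite{Ki}), define the {\bf fiber}
\[Z(p)=\bigcap_{\Gamma\text{ admissible}}\ov{W_p(\Gamma)}.\]

\begin{lemma}\label{lem:fiber}
The fiber $Z(p)$ is a continuum in $J(f)$, and $f(Z(p))\subset Z(f(p))$. If $Z(p)=\{p\}$ for every $p\in\OO$, then {\rm(T1)} holds.
\end{lemma}

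\begin{proof}
The continua $\ov{W_p(\Gamma)}$ form a directed family. So $Z(p)$ is connected, and each of its neighborhoods contains one of them. This also proves the last assertion. Small closed disks in $F(f)$ are admissible, so $Z(p)\subset J(f)$. Finally, $f(W_p(f^{-1}(\Gamma)))\subset W_{f(p)}(\Gamma)$.
\end{proof}

\begin{lemma}\label{lem:cross}
Suppose that a periodic attracting or parabolic Fatou domain is a Jordan domain. Then it has a crosscut with admissible closure whose endpoints are two repelling periodic points.
\end{lemma}

\begin{proof}
On the closed domain, the return map is conjugate to a Blaschke product of degree at least two. This product has infinitely many repelling periodic points on the circle. Choose two which correspond to repelling points of $f$. Linearizing the Blaschke product gives an arc at each of them which is invariant under a local inverse branch. Join the two arcs inside the domain and apply (A).
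\end{proof}

\begin{theoremM}[\cite{Ma}]
Let $x\in J(f)$ be neither a parabolic periodic point nor in the $\omega$-limit set of a recurrent critical point. For every $\eps>0$, there is a neighborhood of $x$ all of whose pullbacks have spherical diameter at most $\eps$.
\end{theoremM}

\begin{proposition}\label{pro:mane}
If $\OO$ avoids the $\omega$-limit sets of the recurrent critical points, then it is tame.
\end{proposition}

\begin{proof}
Ma\~n\'e's Theorem applies at each point of $\OO'$. Put $Y(r)=\bigcup_{x\in\OO'}B(x,r)$. For small $r$, no pullback of $Y(2r)$ contains two critical values. So (T2) follows by induction on the level.

We claim that, for small $r$, a pullback $W$ of $Y(2r)$ of positive level which meets $Y(r)$ has $|W|<r$. Fix $\Pi$ as in Section 3. Fix $r_1$ so small that the compact set $\ov{f(B(r_1))}\sm(B(r_1)\cup\Pi)$ lies in the repelling petals, together with its $\rho$-neighborhood for some $\rho>0$. Let $z\in W\cap B(x,r)$ with $x\in\OO'$. The orbit of $f(z)$ starts in $B(r_1)$ and reaches $Y(2r)$ without meeting $\Pi\cup\OO$. Let $f^j(z)$ be its first point outside $B(r_1)$. Then $B(f^j(z),\rho)$ lies in a repelling petal. Its pullback to $z$ is therefore univalent and omits $x$. The set $f^j(W)$ is a pullback of $Y(2r)$, so its diameter tends to $0$ uniformly as $r\to0$. By Koebe's theorem, $|W|=o(1)|z-x|$, which proves the claim.

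We now follow the construction of nice sets in \cite{R}. Let $V_n(x)$ be the component of $\bigcup_{j=0}^nf^{-j}(Y(r))$ containing $x$. We show by induction that $V_n(x)\subset B(x,2r)$. Let $S$ be a component of $\bigcup_{j=1}^nf^{-j}(Y(r))$ meeting $B(x,r)$, and let $m\geq1$ be least such that $f^m(S)$ meets $Y(r)$. Then $f^m(S)$ lies in some $V_{n-m}(x')\subset Y(2r)$. So $|S|<r$ by the claim, which completes the induction.

Thus the component $V$ of $\bigcup_{j\geq0}f^{-j}(Y(r))$ containing $x$ lies in $B(x,2r)$. The orbit of $\partial V$ avoids $Y(r)$. Hence $f(V)$ is a small neighborhood of $f(x)$ with admissible boundary. Since $f(\OO')=\OO$, this is (T1).
\end{proof}

\begin{proposition}\label{pro:simple}
The parabolic fixed point $p$ of a simple parabolic map is tame.
\end{proposition}

\begin{proof}
A Jordan curve component of $J(f)$ contains no critical value, since its preimage is not branched. So the critical values in $J(f)$ are point components. Choose a compact set $\Gamma\subset F(f)$ which separates them from each other and contains the remaining critical values. The pullbacks of a small neighborhood of $\OO'$ avoid $\Gamma$, so each contains at most one critical value. This gives (T2).

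Suppose that $Z(p)\neq\{p\}$. Then the Julia component $E$ of $p$ is a Jordan curve bounding a fixed superattracting domain, and $Z(p)=E$ by invariance. Take a crosscut of this domain as in Lemma \ref{lem:cross}, and let $y$ be one of its endpoints. Let $N$ be a small linearizing disk at $y$, with the inverse branch $\psi:N\to N$ of the return map. Denote the parabolic domain by $U$.

Every component of $\omC\sm U$ other than $\wh E$ which comes close enough to $y$ lies in $N$. Otherwise, continua disjoint from $U\cup\wh E$ would converge to a non-degenerate subarc of $E$. They would then cross an arc in $U$ landing at an iterated preimage of $p$, since these preimages are dense in $E$.

For $z\in U$ close to $y$, join $z$ to $\psi(z)$ by a short arc outside $\wh E$. By the previous paragraph, we can divert it around the components of $\omC\sm U$ to a path in $U\cap N$. The images of this path under the iterates of $\psi$ form a path in $U$ landing at $y$, with admissible closure by (A). Do this at both endpoints, and join the two paths in $U$. Together with the crosscut, they contain an admissible Jordan curve with points of $E$ on both sides. This contradicts $Z(p)=E$. So (T1) holds by Lemma \ref{lem:fiber}.
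\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rat}]
Combine Theorem \ref{thm:tame} with Propositions \ref{pro:mane} and \ref{pro:simple}.
\end{proof}

\section{Tame cycles of polynomials}

Let $f,\OO,q$ be as in Theorem \ref{thm:poly}, and put $P=f^q$. Condition (T2) holds by the maximum principle. Throughout this section we suppose that $Z=Z(p)$ is non-degenerate for some $p\in\OO$, and we work towards a contradiction. By Lemma \ref{lem:fiber}, $P(Z)\subset Z$. The components of $\wh Z\sm Z$ are Fatou domains with boundary in $Z$.

\subsection{Fixed points in the fiber}

We use the following case of \cite[Theorem 7.5.2]{BFMOT}.

\begin{theoremB}[Blokh--Fokkink--Mayer--Oversteegen--Tymchatyn]
Consider a polynomial with connected Julia set, and a non-degenerate forward invariant continuum in its Julia set. The filling of this continuum contains a fixed attracting or parabolic Fatou domain, or a repelling or parabolic fixed point at which a non-fixed external ray lands, or an irrationally indifferent fixed point.
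\end{theoremB}

Let $Y$ be the component of the filled Julia set containing $Z$. There are disks $U'\Subset U$, bounded by equipotential curves, such that $P:U'\to U$ is polynomial-like with filled Julia set $Y$. Straighten it to a polynomial with connected Julia set \cite{DH}, in such a way that $\partial U$ corresponds to an equipotential. The external rays of that polynomial correspond to arcs in $U\sm Y$ starting on $\partial U$, which we call {\bf $Y$-rays}. A periodic $Y$-ray lands at every repelling or parabolic periodic point of $Y$ \cite[\S18]{M}. A $Y$-ray may meet other Julia components, so we need the next lemma.

\begin{lemma}\label{lem:ray}
Let $\ell$ be a periodic $Y$-ray landing at $y\notin\OO$. There is an admissible set $\Gamma$ with $W_p(\Gamma)\subset U\sm\ov\ell$. There is also an admissible path from $y$ to $\infty$ which lies in the basin of infinity, apart from $y$.
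\end{lemma}

\begin{proof}
Let $k$ be the period of $\ell$. Write $\ov\ell\sm\{y\}=\bigcup_{n\geq0}\ell_n$, where $\ell_0$ is the fundamental segment starting on $\partial U$ and $P^k(\ell_{n+1})=\ell_n$. The endpoints of $\ell_0$ escape to infinity. Take a sublevel set of the Green function at a very small regular value. Its components which meet $\ell_0$ are finitely many disks with closures in $U\sm Y$, and they avoid the endpoints of $\ell_0$. Lift these disks along $\ell$ to disks meeting $\ell_n$. Let $\Gamma_n$ consist of their boundaries and of the part of $\ell_n$ outside them.

Each $\Gamma_n$ is a path-connected compact subset of the basin of infinity, and $P^k(\Gamma_{n+1})\subset\Gamma_n$. By the Schwarz lemma, the lifted disks have bounded hyperbolic diameter in $U\sm Y$. So $\Gamma_n\to y$. By (A), the set $\Gamma=\partial U\cup\{y\}\cup\bigcup_n\Gamma_n$ is admissible. The domain $W_p(\Gamma)$ avoids the lifted disks, so it avoids $\ov\ell$. Finally, $\Gamma$ contains a path from $y$ to $\partial U$, which we continue to $\infty$ in the basin.
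\end{proof}

\begin{proposition}\label{pro:fixed}
The set $\wh Z$ contains an irrationally indifferent fixed point of $P$.
\end{proposition}

\begin{proof}
We apply Theorem B after straightening, and exclude its first two alternatives.

Suppose that $Z$ contains the boundary of a fixed attracting or parabolic domain. This is a Jordan domain, by Roesch and Yin \cite{RY}. Take a crosscut as in Lemma \ref{lem:cross}, and a $Y$-ray at each endpoint. Together they cut $U$ into two domains, each containing points of $Z$. But by Lemma \ref{lem:ray}, $Z$ lies in the closure of one of them.

Suppose that a non-fixed $Y$-ray lands at a fixed point $y\in Z$. Then $y\notin\OO$, because $P$ fixes the petals at $\OO$. The cycle of this ray cuts $U$ into at least two sectors. By Lemma \ref{lem:ray}, $Z\sm\{y\}$ lies in one of them. Near $y$, the map $P$ sends each sector into a different one. This contradicts $P(Z)\subset Z$.
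\end{proof}

\subsection{Irrationally indifferent fixed points}

Let $\alpha\in Y$ be an irrationally indifferent fixed point of $P$ with a critical internal ray $\gamma$. We will join $\alpha$ to a repelling periodic point by an admissible path. The closing argument is that of Przytycki and Zdunik \cite{PZ} for geometric coding trees. Our tree may pass through critical values, so we first select branches on which the degrees stay bounded. We need the following fact from Pesin theory \cite[Section 11.2]{PU}.

\begin{theoremC}
Let $\nu$ be an ergodic $P$-invariant probability measure on $J(P)$ with $\int\log|P'|\,d\nu>0$. For almost every backward orbit $(x_0,x_{-1},\dots)$ in the natural extension, there is $r>0$ such that the pullbacks of $B(x_0,r)$ along this orbit are univalent and their diameters tend to $0$.
\end{theoremC}

The set $P^{-1}(\gamma_1)$ is a finite union of disjoint trees. Continuing $\gamma$ through its critical endpoint by another lift of $\gamma_1$, we get an arc $e_1:[0,1]\to P^{-1}(\gamma_1)$ from $\alpha$ to a point of $P^{-1}(\alpha)\sm\{\alpha\}$. Let $e_0$ be the constant path at $\alpha$.

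We define paths $e_w$ for all non-empty binary words $w$, by induction on the length. The path $e_{wj}$ starts at the end of $e_w$, and $P\circ e_{iw}=e_w$ for $i,j\in\{0,1\}$. The roots of $P(z)=e_w(t)$, counted with multiplicity, can be labelled continuously in $t$. So we can arrange that $e_{0w}(t)=e_{1w}(t)$ only when this point is critical. By induction, for all $z$ and $t$,
\begin{equation}\label{eq:count}
\#\{w:\ w\text{ has length }n+1,\text{ ends in }1,\text{ and }e_w(t)=z\}\leq\deg_zP^n.
\end{equation}
For a binary sequence $\omega$, let $\omega|n$ denote its initial word of length $n$.

\begin{lemma}\label{lem:shift}
There are a non-empty compact shift-invariant set $\Sigma$ of binary sequences and a constant $C$ such that each $\omega\in\Sigma$ contains infinitely many $1$'s and satisfies $|e_{\omega|n}|\leq C2^{-n/4}$ for all $n$.
\end{lemma}

\begin{proof}
Put $b=\deg P$, and let $n_0$ be large. Divide $[0,1]$ into at most $bn_0$ closed intervals $I_i$, so that each arc $e_1(I_i)$ contains at most one critical value of $P^{n_0}$. Choose a disk $U_i\supset e_1(I_i)$ containing no further such value. The only periodic point on $e_1$ is $\alpha$, so an orbit segment ending on $e_1$ meets each critical point at most once. Hence the pullbacks of $U_i$ of level at most $n_0$ have degree at most $2^b$.

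Let $w$ have length $n+1$ and end in $1$. Let $U_i(w)$ be the pullback of $U_i$ of level $n$ containing $e_w(I_i)$. Call $w$ {\bf good} if $P^n$ has degree at most $2^b$ on every $U_i(w)$. By \eqref{eq:count}, for fixed $i$ and $n$, a pullback arises from at most $2^b$ good words. By Lemma \ref{lem:koebe}, $|e_w(I_i)|^2\leq C(n_0)\area U_i(w)$ for good $w$. So $\sum|e_w|^2\leq C_1(n_0)$, where the sum is over the good words of any given length.

Let $n_1$ be large in terms of $n_0$. We forbid the following words:
\begin{itemize}
\item the word consisting of $n_0$ zeros;
\item for $n\geq n_0$, the good words of length $n+1$ for which some $U_i(w)$ contains a critical value of $P$; there are at most $b^22^bn_0$ of them;
\item for $n\geq n_1$, the good words of length $n+1$ with $|e_w|>2^{-n/4}$; there are at most $C_1(n_0)2^{n/2}$ of them.
\end{itemize}
Let $m_k$ be the number of forbidden words of length $k$. Choosing first $n_0$ and then $n_1$, we achieve $\sum_km_k(2/3)^k\leq1/3$. This implies that some sequence avoids all forbidden words \cite{Mi}. Indeed, the numbers $a_n$ of words of length $n$ without forbidden subwords satisfy $a_{n+1}\geq2a_n-\sum_km_ka_{n+1-k}$, and so $a_{n+1}\geq\frac32a_n$ by induction.

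Let $\Sigma$ be the set of all such sequences. By induction on the length, each of their subwords which ends in $1$ is good. For words ending in $0$, the path $e_w$ is constant. The diameter bound follows.
\end{proof}

\begin{lemma}\label{lem:path}
There is an admissible path from $\alpha$ to a repelling periodic point $y\in Y$, obtained by concatenating a sequence of lifts of $e_1$ under iterates of $P$ which converges to $y$.
\end{lemma}

\begin{proof}
For $\omega\in\Sigma$, the concatenation of the paths $e_{\omega|n}$ converges to a point $x(\omega)$. The map $x$ is continuous and semi-conjugates the shift to $P$. The path $e_{\omega|n}$ lies in $B(x(\omega),C_22^{-n/4})$, and $P^{n-1}$ maps it onto $e_1$ for infinitely many $n$. In particular, $x(\omega)\in J(P)$.

Take an ergodic shift-invariant probability measure on $\Sigma$, and let $\nu$ be its image under $x$. We claim that $\int\log|P'|\,d\nu>0$. Otherwise $\int\log(|P'|+s)\,d\nu<\frac18\log2$ for some $s>0$. By the ergodic theorem, a typical point $z=x(\omega)$ then satisfies
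\[\prod_{j<k}\big(|P'(P^j(z))|+s\big)\leq C_32^{k/8}\quad\text{for all }k.\]
Since $P'$ is uniformly continuous near $J(P)$, induction on $k\leq n$ shows that $P^k(B(z,C_22^{-n/4}))$ has diameter $O(2^{-n/8})$ for large $n$. This contradicts the previous paragraph.

By Theorem C and Poincar\'e recurrence in the natural extension, there are $\omega\in\Sigma$ and a disk $B=B(x(\omega),r)$ with the following property. For every $m$, there are words $u$ of arbitrarily large length $n$ such that $u\omega\in\Sigma$ and $(u\omega)|m=\omega|m$, and such that $P^n$ has a univalent inverse branch $\psi$ on $B$ with $\psi(x(\omega))=x(u\omega)$ and $|\psi(B)|<r/4$.

Fix $m$ so large that $\sum_{k>m}|e_{\omega'|k}|<r/4$ for all $\omega'\in\Sigma$, and take such a word $u$. Let $z$ be the end of $e_{\omega|m}$, and let $\beta$ be the concatenation of the paths $e_{(u\omega)|k}$ for $m<k\leq m+n$. Both $\beta$ and $x(u\omega)$ lie in $B(x(\omega),r/2)$, so $\psi(B)\Subset B$. The path $\beta$ starts at $z$. It ends at $\psi(z)$, because the remaining part of the branch $u\omega$ is a lift of the part of the branch $\omega$ after $z$, and converges to $x(u\omega)$.

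So the paths $\beta,\psi(\beta),\psi^2(\beta),\dots$ join up and converge to the fixed point $y$ of $\psi$, which is a repelling periodic point. Precede them by $e_{\omega|1},\dots,e_{\omega|m}$. The resulting path lies in the filled Julia set, and hence in $Y$. The set $\ov{\bigcup_n\gamma_n}$ is admissible by (A), and therefore so is each $e_w$. Another application of (A) shows that the whole path is admissible.
\end{proof}

\begin{proposition}\label{pro:hedge}
An irrationally indifferent fixed point $\alpha$ of $P$ with a critical internal ray does not belong to $\wh Z$.
\end{proposition}

\begin{proof}
Suppose that $\alpha\in\wh Z\subset Y$. Using the local inverse of $P$ at $\alpha$, define germs of arcs $\gamma_n$ also for $n<0$. The germs $(\gamma_n)_{n\in\mathbb Z}$ are ordered like $(n\theta)_{n\in\mathbb Z}$ in $\mathbb R/\mathbb Z$, for an irrational $\theta$.

The paths in Lemmas \ref{lem:path} and \ref{lem:ray} contain an admissible arc $\beta$ from $\alpha$ to $\infty$. Near $\alpha$ it lies in finitely many of the germs $\gamma_n$, so it coincides with one of them, say $\gamma_i$. A lift $\beta'$ of $\beta$ under $P$, starting at $\alpha$, is an admissible arc to $\infty$ with germ $\gamma_{i-1}$. Follow $\beta'$ until it first meets $\beta$ again. This produces an admissible Jordan curve $\Gamma\subset\beta\cup\beta'$ through $\alpha$. Its side $O$ not containing $p$ is disjoint from $Z$. Near $\alpha$, the domain $O$ is a sector between $\gamma_i$ and $\gamma_{i-1}$, corresponding to an open interval $I\subset\mathbb R/\mathbb Z$.

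If $\alpha$ is a Cremer point, then $\alpha\in Z$. Finitely many of the intervals $I-k\theta$, $k\geq0$, cover the circle. So the sets $P^{-k}(O)$ cover a punctured neighborhood of $\alpha$. They all avoid $Z$, which is impossible for a non-degenerate continuum containing $\alpha$.

If $\alpha$ is the center of a Siegel disk, then the boundary of this disk lies in $Z$, and every $\gamma_n$ with $n\geq0$ meets it. Choose $n\geq2$ with $n\theta\in I$. A point of $\Gamma$ escapes to infinity, or is eventually mapped to the repelling point $y$ or into $\gamma_1$. So $\gamma_n\cap\Gamma=\{\alpha\}$, and hence $\gamma_n\sm\{\alpha\}\subset O$. Thus $O$ meets $Z$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:poly}]
By Theorem \ref{thm:tame} and Lemma \ref{lem:fiber}, it suffices to rule out a non-degenerate fiber $Z$. By Proposition \ref{pro:fixed}, $\wh Z$ would contain an irrationally indifferent fixed point $\alpha$ of $P$. In case (1), this contradicts Proposition \ref{pro:hedge}.

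In case (2), we use the separation theorem of Goldberg and Milnor \cite[Theorem 3.3]{GM}. It states that the closures of the fixed external rays of $P$ cut the plane into regions, each of which contains exactly one fixed point or fixed parabolic domain, and not both. The rays landing on $\OO$ are fixed by $P$. Let $\Gamma$ be the admissible set formed by $\infty$ and the closures of the other fixed rays. Since $Z\subset\ov{W_p(\Gamma)}$ and $\Gamma\cap J(f)$ is a finite set of repelling or parabolic points, we have $\alpha\in W_p(\Gamma)$. The region containing $\alpha$ does not contain $p$, so it is a proper subset of $W_p(\Gamma)$. It is therefore adjacent to a ray landing on $\OO$, and contains a sector at the landing point. By hypothesis it then contains a fixed parabolic domain as well as $\alpha$, a contradiction.
\end{proof}

\begin{thebibliography}{BFMOT}
{\small
\bibitem[BFMOT]{BFMOT} A. Blokh, R. Fokkink, J. Mayer, L. Oversteegen and E. Tymchatyn, \textit{Fixed point theorems for plane continua with applications}, Mem. Amer. Math. Soc., 224 (2013), No. 1053.

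\bibitem[B]{B} B. Bojarski, \textit{Remarks on Sobolev imbedding inequalities}, Lecture Notes in Math. 1351, Springer, 1988, 52--68.

\bibitem[CT]{CT} G. Cui and L. Tan, \textit{Hyperbolic-parabolic deformations of rational maps}, Sci. China Math., 61 (2018), 2157--2220.

\bibitem[DH]{DH} A. Douady and J. H. Hubbard, \textit{On the dynamics of polynomial-like mappings}, Ann. Sci. \'Ecole Norm. Sup., 18 (1985), 287--343.

\bibitem[DLi]{DLi} D. Dudko and W. R. Lim, \textit{Uniform bounds for bubbles of neutral quadratic polynomials}, arXiv:2609.15500.

\bibitem[DLZ]{DLZ} D. Dudko, Y. Luo and R. Zhang, \textit{Multicritical pseudo-Siegel bounds and the optimality of the Brjuno condition for all neutral polynomials}, arXiv:2610.37468.

\bibitem[DL]{DL} D. Dudko and M. Lyubich, \textit{Uniform a priori bounds for neutral renormalization}, arXiv:2210.09280.

\bibitem[GGP1]{GGP1} N. Gao, Y. Gao and W. Peng, \textit{On the parabolic Fatou domains}, arXiv:2509.09914.

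\bibitem[GGP2]{GGP2} N. Gao, Y. Gao and W. Peng, \textit{Rigidity of simple parabolic maps}, arXiv:2608.22328.

\bibitem[GM]{GM} L. Goldberg and J. Milnor, \textit{Fixed points of polynomial maps. II. Fixed point portraits}, Ann. Sci. \'Ecole Norm. Sup., 26 (1993), 51--98.

\bibitem[Ha1]{Ha1} P. Ha\"issinsky, \textit{Chirurgie parabolique}, C. R. Acad. Sci. Paris S\'er. I, 327 (1998), 195--198.

\bibitem[Ha2]{Ha2} P. Ha\"issinsky, \textit{D\'eformation J-\'equivalente de polyn\^omes g\'eom\'etriquement finis}, Fund. Math., 163 (2000), 131--141.

\bibitem[HK]{HK} J. Heinonen and P. Koskela, \textit{Definitions of quasiconformality}, Invent. Math., 120 (1995), 61--79.

\bibitem[Ka]{Ka} T. Kawahira, \textit{Semiconjugacies between the Julia sets of geometrically finite rational maps}, Ergodic Theory Dynam. Systems, 23 (2003), 1125--1152; Part II in Dynamics on the Riemann Sphere, Eur. Math. Soc., 2006, 131--138.

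\bibitem[Ki]{Ki} J. Kiwi, \textit{Real laminations and the topological dynamics of complex polynomials}, Adv. Math., 184 (2004), 207--267.

\bibitem[Ma]{Ma} R. Ma\~n\'e, \textit{On a theorem of Fatou}, Bol. Soc. Brasil. Mat., 24 (1993), 1--11.

\bibitem[Mi]{Mi} J. S. Miller, \textit{Two notes on subshifts}, Proc. Amer. Math. Soc., 140 (2012), 1617--1622.

\bibitem[M]{M} J. Milnor, \textit{Dynamics in One Complex Variable}, 3rd edition, Princeton University Press, 2006.

\bibitem[PR]{PR} C. L. Petersen and P. Roesch, \textit{The parabolic Mandelbrot set}, arXiv:2107.09407.

\bibitem[PU]{PU} F. Przytycki and M. Urba\'nski, \textit{Conformal Fractals: Ergodic Theory Methods}, Cambridge University Press, 2010.

\bibitem[PZ]{PZ} F. Przytycki and A. Zdunik, \textit{Density of periodic sources in the boundary of a basin of attraction for iteration of holomorphic maps: geometric coding trees technique}, Fund. Math., 145 (1994), 65--77.

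\bibitem[R]{R} J. Rivera-Letelier, \textit{A connecting lemma for rational maps satisfying a no-growth condition}, Ergodic Theory Dynam. Systems, 27 (2007), 595--636.

\bibitem[RY]{RY} P. Roesch and Y. Yin, \textit{Bounded critical Fatou components are Jordan domains for polynomials}, Sci. China Math., 65 (2022), 331--358.

\bibitem[S]{S} O. Schramm, \textit{Transboundary extremal length}, J. Anal. Math., 66 (1995), 307--329.

\bibitem[Z]{Z} G. Zhang, \textit{All bounded type Siegel disks of rational maps are quasi-disks}, Invent. Math., 185 (2011), 421--466.
}
\end{thebibliography}
\end{document}
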